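\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathptmx,amsmath,amssymb,mathtools}
\usepackage{fullpage,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddc}{dd^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cc}{\Subset}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\begin{document}
\title[A finite comparison principle]{A FINITE COMPARISON PRINCIPLE FOR MONGE-AMP\`ERE EQUATIONS\\ON COMPACT COMPLEX MANIFOLDS AND APPLICATIONS}
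\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We describe all bounded solutions of $(\omega+dd^cu)^n=f\,dV$ on an arbitrary compact complex manifold. Here $0\le f\in L^p$, $p>1$, and $\omega$ is a Hermitian metric or a semipositive big form, not assumed closed. A subsolution lies below a solution as soon as finitely many of its averages do, and these averages identify the solutions modulo constants with a convex body of finite dimension. We deduce uniqueness of singular Chern--Ricci-flat metrics on log terminal varieties, and uniqueness for all Hermitian metrics in an explicit $C^0$-neighborhood of a K\"ahler metric. Conversely, on every compact complex manifold of dimension at least three, convex bodies of every finite dimension occur, for smooth densities vanishing only on a real hypersurface.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

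Uniqueness for a complex Monge-Amp\`ere equation is usually derived from a comparison principle. On domains in $\mathbb C^n$, this principle transfers an inequality from the boundary to the interior \cite{BT82}. Do and Pham \cite{DP26} recently proved comparison, domination and uniqueness theorems for local potentials on complex manifolds. Their domination and uniqueness results need a global psh function whose Monge-Amp\`ere measure has positive density, so they do not reach compact manifolds.

On compact K\"ahler manifolds, solutions are unique up to constants \cite{Blocki03,Dinew09b}. On compact Hermitian manifolds, existence was proved by Tosatti and Weinkove \cite{TW10} for smooth positive densities, and by Ko\l odziej and Nguyen \cite{KN15} for densities in $L^p$. Guedj and Lu \cite{GL23} treated semipositive big forms and constructed singular Chern--Ricci-flat metrics. The regularity of bounded solutions is studied in \cite{LPT21,BLZ26}.

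When the reference form is not closed, the total mass depends on the potential and the usual comparison principle is lost. Ko\l odziej and Nguyen \cite[Theorem A]{KN19} proved uniqueness for Hermitian metrics and densities bounded away from zero, and asked whether this lower bound can be removed or weakened. It is kept in the stability theorem of Lu, Phung and T\^o \cite[Theorem 1.3]{LPT21}; see also the discussion in \cite{LP25}.

In this paper we determine the structure of the solution set with no lower bound on the density and no condition on the manifold. The part of the boundary is played by finitely many sets, on each of which all subsolutions agree up to constants. This gives a comparison principle with finitely many conditions, a parametrization of all solutions, and new uniqueness theorems. We also show that every number of such sets occurs on every manifold of dimension at least three.

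Let $X$ be a compact connected complex manifold of dimension $n$. Fix a Hermitian metric $\gamma$ and put $dV=\gamma^n$. Let $\omega$ be a smooth semipositive $(1,1)$-form, not necessarily closed. We assume that $\omega$ is \emph{big}: $\omega+\ddc\rho\ge\epsilon\gamma$ for some quasi-psh function $\rho$ and some $\epsilon>0$. Hermitian metrics are big. Write $\cP$ for the set of bounded $\omega$-psh functions, and put
\[
\omega_u=\omega+\ddc u,\qquad v_-(\omega)=\inf_{u\in\cP}\int_X\omega_u^n .
\]
Let $0\le f\in L^p(dV)$, with $p>1$ and $\|f\|_p>0$. By \cite{KN15,GL23}, the equation $\omega_u^n=cf\,dV$ has a solution in $\cP$ for exactly one constant $c>0$. We call $f$ \emph{admissible} if $c=1$; this is only a normalization. For admissible $f$, put $\mu=f\,dV$ and define the sets of solutions and subsolutions by
\[
\cS=\{u\in\cP:\omega_u^n=\mu\},\qquad \cV=\{v\in\cP:\omega_v^n\ge\mu\}.
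\]
Both $\cS$ and $\mathbb R^N$ carry the supremum norm.

\begin{theorem}\label{th:main}
Let $f\in L^p$ be admissible. There are an integer $N=N(\omega,f)\ge1$ and disjoint Borel sets $A_1,\ldots,A_N$ of positive $\mu$-measure for which the averages
\[
\ell_i(v)=\frac1{\mu(A_i)}\int_{A_i}v\,d\mu,\qquad \ell=(\ell_1,\ldots,\ell_N),
\]
have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The difference of two subsolutions is constant $\mu$-almost everywhere on each $A_i$, and
\begin{equation}
\sup_X(v-u)=\max_{1\le i\le N}\bigl(\ell_i(v)-\ell_i(u)\bigr)\qquad(u\in\cS,\ v\in\cV).\label{eq:comparison}
\end{equation}
\item The map $\ell$ is an isometry of $\cS$ onto a closed convex set $\cC\subset\mathbb R^N$ with nonempty interior. This set equals $\ell(\cV)$ and is stable under coordinatewise maxima. The quotient $\cS/\mathbb R$ is homeomorphic to a closed ball of dimension $N-1$.
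\item We have $N\le C\|f\|_p^p$, with $C=C(X,\omega,\gamma,p)$, and $Nv_-(\omega)\le\mu(X)$.
\end{enumerate}
\end{theorem}

If $\omega$ is Hermitian, all solutions are continuous \cite[Theorem 1.5]{LPT21}. Choose a point in the support of each measure $\ind_{A_i}\mu$. Then two solutions that agree at these $N$ points agree everywhere.

Uniqueness up to constants means that $N=1$. Our first criterion replaces the lower bound in \cite{KN19} by a connectedness condition.

\begin{theorem}\label{th:connected}
Let $f\in L^p$ be admissible. Suppose that $f$ is locally bounded away from zero on an open set $G$ and vanishes almost everywhere outside $G$. Then each $A_i$ is, up to a $\mu$-null set, a union of connected components of $G$. In particular, if $G$ is connected, the bounded solution is unique up to a constant.
\end{theorem}

\begin{corollary}\label{cor:klt}
Let $Y$ be a compact connected normal complex space of dimension $n$ with log terminal singularities. Let $\omega_Y$ be a Hermitian form on $Y$ and let $\mu_Y$ be an adapted measure in the sense of \cite{EGZ09}. Then the bounded $\omega_Y$-psh solution of $(\omega_Y+\ddc u)^n=c\mu_Y$ is unique up to a constant.
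\end{corollary}

Thus the singular Chern--Ricci-flat metrics of \cite{GL23} are determined by the reference form. The second criterion puts no condition on the measure.

\begin{theorem}\label{th:pinching}
If $u,v\in\cP$ satisfy $\omega_u^n=\omega_v^n$ and $\int_X\omega_u^n<2v_-(\omega)$, then $u-v$ is constant. If $\omega_0\le\omega\le\Lambda\omega_0$ for a K\"ahler metric $\omega_0$, then $N(\omega,f)\le\Lambda^n$ for every admissible $f$. If moreover $\Lambda<2^{1/n}$, the map $u\mapsto\omega_u^n$ is injective on $\cP/\mathbb R$.
\end{theorem}

In dimension at least three, the manifold itself imposes no restriction on $N$.

\begin{theorem}\label{th:realization}
Let $X$ be any compact connected complex manifold of dimension $n\ge3$, and let $N\ge1$. There are a Hermitian metric $\omega$ and a smooth admissible density $f\ge0$, whose zero set is a smooth real hypersurface, such that $N(\omega,f)=N$.
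\end{theorem}

Consequently, on each such manifold the spaces $\cS/\mathbb R$ that occur are, up to homeomorphism, exactly the closed balls of finite dimension. Also, connectedness in Theorem~\ref{th:connected} cannot be replaced by positivity of $f$ almost everywhere. We do not determine which convex sets $\cC$ occur, nor whether the constant $2^{1/n}$ is optimal.

The proof of Theorem~\ref{th:main} starts from a lower bound for the mass of the set where a subsolution touches a solution. For continuous solutions and Hermitian $\omega$, such a bound is implicit in \cite[Lemma 3.4]{KN19}. We obtain it from the envelopes used by Guedj and Lu in \cite[Proposition 2.8]{GL22}. The main step is to show that minimal contact sets are rigid and carry all the freedom in the equation. They are analogous to the components of the Aubry set in weak KAM theory \cite{FS04}, and part (ii) parallels the theorem of Akian and Gaubert on convex monotone maps of $\mathbb R^d$ \cite{AG03}. Theorem~\ref{th:connected} also uses a local form of the collar estimate in \cite[Section 3]{KN19}.

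Theorem~\ref{th:realization} rests on a geometric result, Theorem~\ref{th:concave}: every compact complex manifold of dimension at least three contains arbitrarily many disjoint smoothly bounded domains with a strictly pseudoconcave direction at each boundary point. Compact pseudoconcave sets also appear in \cite{DT26}, as obstructions to the passage from local to global maximality.

\section{Preliminaries}

Locally, $\omega_u^n$ is a sum of Bedford--Taylor products with smooth coefficients. Hence the Chern--Levine--Nirenberg inequalities apply, and the operator is continuous along uniformly convergent sequences and along uniformly bounded monotone sequences \cite{BT82}. The convergence persists after multiplication by uniformly bounded quasi-continuous weights converging in capacity \cite[Theorem 4.26]{GZ17}. An inequality between two quasi-psh functions that holds almost everywhere holds everywhere. We also need the following facts.

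\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For bounded $\omega$-psh functions $u,v$ on an open set,
\[
\omega_{\max(u,v)}^n\ge\ind_{\{u>v\}}\omega_u^n+\ind_{\{u\le v\}}\omega_v^n .
\]
If $v\le u$, then $\omega_v^n\le\omega_u^n$ on $\{u=v\}$ \cite[Lemma 1.2]{GL22}.

\item Let $h$ be bounded and quasi-continuous. There is a largest function $P_\omega(h)\in\cP$ lying below $h$ outside a pluripolar set. Its Monge-Amp\`ere measure is carried by $\{P_\omega(h)=h\}$ \cite[Theorem 2.3]{GL22}.

\item On an open set, let $\omega_1,\ldots,\omega_n$ be smooth semipositive forms, let $u_j$ be bounded and $\omega_j$-psh, and let $\nu$ be a measure vanishing on pluripolar sets. If $(\omega_j+\ddc u_j)^n\ge a_j\nu$ with $0\le a_j\in L^1(\nu)$, then
\[
(\omega_1+\ddc u_1)\wedge\cdots\wedge(\omega_n+\ddc u_n)\ge(a_1\cdots a_n)^{1/n}\nu .
\]
For closed forms this is Dinew's inequality \cite{Dinew09a}. In general, apply it near each point to forms $\beta_j$ with constant coefficients such that $\omega_j\le\beta_j\le\omega_j+\epsilon\gamma$. This proves the inequality with $\omega_j+\epsilon\gamma$ on the left, and we let $\epsilon\downarrow0$.

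\item Let $u,v\in\cP$ and $0\le c<1$. If $\omega_u^n\le c\,\omega_v^n$ on $\{u<v\}$, then $u\ge v$. This is \cite[Proposition 2.8]{GL22}, which applies because big forms are non-collapsing \cite{GL23}. Applying it to $u$ and $v-\epsilon$, we obtain, for any positive measure $\nu$,
\begin{equation}
\omega_u^n\le e^u\nu,\quad\omega_v^n\ge e^v\nu\quad\Longrightarrow\quad v\le u.\label{eq:exp}
\end{equation}

\item If $0\le g\in L^p$ and $\|g\|_p>0$, there are $u,w\in\cP$ and $c>0$ with $\omega_u^n=cg\,dV$ and $\omega_w^n=e^wg\,dV$ \cite{GL23}. For Hermitian $\omega$, see \cite{KN15,Nguyen16}.
\end{enumerate}

By (a) and (c), the set $\cV$ is convex and stable under maxima. Both $\cV$ and $\cS$ are stable under uniform limits and addition of constants.

The next lemma is known for Hermitian metrics \cite[Proposition 2.4]{KN19}.

\begin{lemma}\label{lem:kappa}
There is $\kappa=\kappa(X,\omega,\gamma,p)>0$ such that $\|g\|_p\ge\kappa$ whenever $g\,dV=\omega_\phi^n$ for some $\phi\in\cP$.
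\end{lemma}
\begin{proof}
Otherwise there are $\phi_k\in\cP$ with $\omega_{\phi_k}^n=g_k\,dV$ and $\|g_k\|_p\le4^{-k}$. Put $g=1+\sum_k2^kg_k\in L^p$. By (e), there are $\psi\in\cP$ and $c>0$ with $\omega_\psi^n=cg\,dV$. For large $k$ we have $\omega_{\phi_k}^n\le\frac12\omega_\psi^n$. Then (d) gives $\phi_k\ge\psi+C$ for every constant $C$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:perron}
For every $w\in\cV$ there is $\widehat w\in\cS$ with $\widehat w\ge w$ and the following property: if $\phi\in\cP$, $\phi\ge w$ and $\omega_\phi^n\le\mu$, then $\widehat w\le\phi$.
\end{lemma}
\begin{proof}
Put $w_0=w$ and use (e) to define $w_{k+1}\in\cP$ by
\[
\omega_{w_{k+1}}^n=e^{w_{k+1}-w_k}\mu .
\]
Let $\phi$ be as in the statement; a solution plus a large constant is an example. Suppose that $w_k\in\cV$ and $w_k\le\phi$. Two applications of \eqref{eq:exp}, with $\nu=e^{-w_k}\mu$, give $w_k\le w_{k+1}\le\phi$. In particular $w_{k+1}\in\cV$. Thus $(w_k)$ increases and stays below $\phi$, and $w_{k+1}-w_k\to0$ pointwise and boundedly. The upper regularization $\widehat w$ of $\lim w_k$ is therefore a solution. It does not depend on $\phi$, and $w\le\widehat w\le\phi$.
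\end{proof}

\section{Contact sets and a strong maximum principle}

For $u,v\in\cP$, put
\[
K(u,v)=\Bigl\{x\in X:v(x)-u(x)=\sup_X(v-u)\Bigr\}.
\]
Since $u$ need not be continuous, it is not yet clear that this Borel set is nonempty.

\begin{lemma}\label{lem:extra}
Let $u,v\in\cP$ satisfy $h=u-v\ge0$ and $\omega_u^n\le\omega_v^n$. For $B>0$, put $\phi_B=P_\omega(u+Bh)$. Then
\[
\phi_B\le u+Bh\quad\text{on }X,\qquad\omega_{\phi_B}^n\le\omega_u^n .
\]
If $\inf_Xh=0$ and $\delta>0$, then $\omega_{\phi_B}^n$ is carried by $\{h<\delta\}$ for all large $B$.
\end{lemma}
\begin{proof}
Put $\nu=\omega_u^n$ and $\psi=(\phi_B+Bv)/(1+B)\in\cP$. We have $\psi\le u$ almost everywhere, hence everywhere. This is the first inequality. By (b), $\omega_{\phi_B}^n$ is carried by
\[
D=\{\phi_B=u+Bh\}=\{\psi=u\},
\]
and (a) gives $\omega_\psi^n\le\nu$ on $D$. Since $\omega_{\phi_B}^n\le(1+B)^n\omega_\psi^n$, we can write $\omega_{\phi_B}^n=a\nu$, where $a$ is bounded and vanishes outside $D$. By (c) and $\omega_v^n\ge\nu$,
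\[
\left(\frac{a^{1/n}+B}{1+B}\right)^n\nu\le\omega_\psi^n\le\nu\quad\text{on }D.
\]
Hence $a\le1$ holds $\nu$-almost everywhere.

Suppose that $\inf_Xh=0$. The set $\{h<\delta/2\}$ has positive volume, since otherwise $u\ge v+\delta/2$ everywhere. The integrals $\int_X(\sup_X\phi-\phi)\,dV$ are bounded uniformly in $\phi\in\cP$. Integrating over $\{h<\delta/2\}$ gives $\sup_X\phi_B\le B\delta/2+C$, with $C$ independent of $B$. On $D$ we therefore have $Bh\le B\delta/2+C-\inf_Xu$. Thus $D\subset\{h<\delta\}$ for large $B$.
\end{proof}

\begin{proposition}\label{prop:mass}
Let $u,v\in\cP$ satisfy $\omega_u^n\le\omega_v^n$. Then $\int_{K(u,v)}\omega_u^n\ge v_-(\omega)$. If $\omega_u^n=f\,dV$ with $f\in L^p$, then also
\[
\int_{K(u,v)}f^p\,dV\ge\kappa^p .
\]
\end{proposition}
\begin{proof}
Add a constant to $v$ so that $h=u-v$ has infimum zero. For each $\delta>0$, Lemma~\ref{lem:extra} provides $\phi\in\cP$ with $\omega_\phi^n\le\ind_{\{h<\delta\}}\omega_u^n$. The definition of $v_-(\omega)$ and Lemma~\ref{lem:kappa} give the two inequalities with $\{h<\delta\}$ in place of $K(u,v)$. These sets decrease to $K(u,v)$ as $\delta\downarrow0$.
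\end{proof}

\begin{proposition}\label{prop:strong}
Let $u,v\in\cP$ satisfy $\omega_u^n\le\omega_v^n$. Let $G$ be a connected open set on which $\omega_u^n$ locally dominates a positive multiple of $dV$. Then one of the sets $G\cap K(u,v)$ and $G\setminus K(u,v)$ has volume zero.
\end{proposition}
\begin{proof}
Normalize $h=u-v$ to have infimum zero. We show that $\ind_{\{h=0\}}$ has zero distributional gradient on $G$. Work in a small coordinate ball in $G$. Gradients, traces and determinants refer to these coordinates, and integrals of functions are taken with respect to Lebesgue measure.

Let $\alpha$ be the absolutely continuous part of the current $\omega_u$. By (c), there is $c>0$ such that the measure $\omega_u\wedge\beta^{n-1}$ dominates $c$ times Lebesgue measure for every constant positive form $\beta$ of determinant one. The same then holds for $\alpha\wedge\beta^{n-1}$. Minimizing over a countable dense set of such forms gives $\det\alpha\ge c'>0$ almost everywhere. Diagonalizing $\alpha$, we deduce that
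\begin{equation}
|\nabla h|^2\,dV\le C(\tr\alpha)\,dh\wedge d^ch\wedge\alpha^{n-1}\quad\text{almost everywhere}.\label{eq:pointwise}
\end{equation}

Let $h_j,\alpha_j,\beta_j$ be the convolutions of $h,\omega_u,\omega_v$ with a standard approximate identity, and put $T_j=\sum_{k=0}^{n-1}\alpha_j^k\wedge\beta_j^{n-1-k}$. Then $h_j\ge0$ and $\ddc h_j\wedge T_j=\alpha_j^n-\beta_j^n$. For a test function $\eta\ge0$ and $\delta>0$, Stokes' theorem gives
\[
\frac1{\delta^2}\int\eta e^{-h_j/\delta}dh_j\wedge d^ch_j\wedge T_j
=\int e^{-h_j/\delta}\ddc(\eta T_j)+\frac1\delta\int\eta e^{-h_j/\delta}(\alpha_j^n-\beta_j^n).
\]
The forms $d\alpha_j=d\beta_j$ are convolutions of $d\omega$. Thus the Chern--Levine--Nirenberg inequalities bound the total variation of $\ddc(\eta T_j)$, and the first term on the right is bounded independently of $j$ and $\delta$. As $j\to\infty$, the last integral tends to $\int\eta e^{-h/\delta}(\omega_u^n-\omega_v^n)\le0$. Moreover, $T_j\ge\alpha_j^{n-1}$, while $\alpha_j\to\alpha$ and $\nabla h_j\to\nabla h$ almost everywhere. Fatou's lemma yields
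\begin{equation}
\frac1{\delta^2}\int\eta e^{-h/\delta}dh\wedge d^ch\wedge\alpha^{n-1}\le C,\label{eq:energy}
\end{equation}
with $C$ independent of $\delta$.

The Sobolev function $h$ has zero gradient almost everywhere on $\{h=0\}$. By \eqref{eq:pointwise}, \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\[
\int\eta\,\bigl|\nabla e^{-h/\delta}\bigr|\le C\left(\int_{\{h>0\}}\eta e^{-h/\delta}\tr\alpha\right)^{1/2}.
\]
The right side tends to zero with $\delta$, because $\tr\alpha$ is locally integrable. Since $e^{-h/\delta}\to\ind_{\{h=0\}}$ boundedly, the assertion follows.
\end{proof}

\section{Proofs of the comparison and uniqueness theorems}

Fix an admissible $f$ and put $m=f^p\,dV$. In this section, null sets and the words ``almost everywhere'' refer to $\mu$, or equivalently to $m$.

\begin{definition}
A \emph{contact set} of $u\in\cS$ is a set $K(u,v)$ with $v\in\cV$. It is \emph{minimal} if every contact set of $u$ contained in it has the same $m$-measure. A set is \emph{critical} if it is a minimal contact set of some solution.
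\end{definition}

By Proposition~\ref{prop:mass}, every contact set $K$ satisfies
\begin{equation}
m(K)\ge\kappa^p,\qquad\mu(K)\ge v_-(\omega).\label{eq:quantum}
\end{equation}

\begin{lemma}\label{lem:minimal}
Let $u\in\cS$. Every contact set of $u$ contains a minimal one. Two minimal contact sets of $u$ are disjoint or agree up to a null set. In particular, up to null sets there are only finitely many of them.
\end{lemma}
\begin{proof}
We first show that a nonempty intersection of countably many contact sets $K(u,v_k)$ is a contact set. Normalize $\sup_X(v_k-u)=0$. Choose $s_k>0$ with $\sum s_k\le1$ and $\sum s_k\|v_k-u\|_\infty<\infty$. The function
\[
v=u+\sum_ks_k(v_k-u)
\]
is a uniform limit of convex combinations of subsolutions, so $v\in\cV$. We have $v\le u$, with equality exactly on $\bigcap_kK(u,v_k)$.

Given a contact set $K_0$, choose inductively contact sets $K_{k+1}\subset K_k$ such that
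\[
m(K_{k+1})\le2^{-k}+\inf\{m(K):K\subset K_k\text{ is a contact set of }u\}.
\]
Their intersection $A$ is nonempty by \eqref{eq:quantum}, so it is a contact set. Any contact set $K\subset A$ satisfies $m(K)\ge m(A)-2^{-k}$ for all $k$. Hence $A$ is minimal.

If two minimal contact sets meet, their intersection is a contact set and so has full measure in both. Finiteness follows from \eqref{eq:quantum}.
\end{proof}

\begin{lemma}\label{lem:rigid}
The difference of two subsolutions is constant almost everywhere on every critical set. Up to null sets, two critical sets are disjoint or equal.
\end{lemma}
\begin{proof}
Let $A=K(u,v)$ be a minimal contact set of $u\in\cS$, with $\sup_X(v-u)=0$. Let $w\in\cV$. For $0<s<1$, the function $(1-s)v+sw$ belongs to $\cV$. By Lemma~\ref{lem:minimal},
\[
\psi_s=(1-s)(v-u)+s(w-u)
\]
equals its supremum on some minimal contact set of $u$. There are finitely many such sets up to null sets. Hence there are one such set $A'$ and a strictly decreasing sequence $s_k\to0$ with $\psi_{s_k}=\sup_X\psi_{s_k}$ almost everywhere on $A'$.

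Using two values of $k$, we see that both $v-u$ and $w-u$ are constant almost everywhere on $A'$. Letting $k\to\infty$ gives $v=u$ almost everywhere on $A'$. Thus $A'$ meets $A$, and the two sets agree up to a null set. This proves that $w-u$ is constant almost everywhere on $A$ for every $w\in\cV$, which is the first assertion.

Let $A''$ be a critical set with $\mu(A\cap A'')>0$. The constant value of $v-u$ on $A''$ must be zero. Hence $A''\subset A$ up to a null set, and the reverse inclusion follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lem:rigid} and \eqref{eq:quantum}, there are finitely many critical sets up to null sets. Choose disjoint representatives $A_1,\ldots,A_N$ contained in $\{f>0\}$. Summing \eqref{eq:quantum} proves (iii), with $C=\kappa^{-p}$. The first part of (i) is Lemma~\ref{lem:rigid}. For $u\in\cS$ and $v\in\cV$, the set $K(u,v)$ contains some $A_i$ up to a null set. This gives \eqref{eq:comparison}.

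Applying \eqref{eq:comparison} to two solutions in both orders shows that $\ell$ is an isometry on $\cS$. Since $\cS$ is complete, $\cC=\ell(\cS)$ is closed. By the definition of a critical set, for each $i$ there are $u_i\in\cS$ and $v_i\in\cV$ such that
\begin{equation}
v_i\le u_i,\qquad\ell_i(u_i-v_i)=0,\qquad\ell_j(u_i-v_i)>0\quad(j\ne i).\label{eq:peak}
\end{equation}

We next prove that $\ell(\widehat w)=\ell(w)$ for $w\in\cV$, where $\widehat w$ is given by Lemma~\ref{lem:perron}. Fix $i$. Add a common constant to $u_i$ and $v_i$ so that $\ell_i(u_i)=\ell_i(w)$. For large $B$, \eqref{eq:peak} gives
\[
\ell_j\left(\frac{w+Bv_i}{1+B}\right)\le\ell_j(u_i)\qquad(1\le j\le N).
\]
By \eqref{eq:comparison}, it follows that $w\le u_i+B(u_i-v_i)$ on $X$. Hence $w$ lies below the envelope $\phi_B$ of the right side. Lemma~\ref{lem:extra} gives $\omega_{\phi_B}^n\le\mu$, and therefore
\[
w\le\widehat w\le\phi_B\le u_i+B(u_i-v_i).
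\]
The two outer functions have the same average over $A_i$. Thus $\ell_i(\widehat w)=\ell_i(w)$.

We conclude that $\cC=\ell(\cV)$, and so $\cC$ is convex. By (i), $\ell(\max(v,w))=\max(\ell(v),\ell(w))$ for $v,w\in\cV$. Hence $\cC$ is stable under maxima.

Let $E$ be the linear space parallel to the affine hull of $\cC$, and let $a$ be a relative interior point of $\cC$. For small $b\in E$, we have $a+b_+=\max(a,a+b)\in\cC$. Thus $E$ is stable under $b\mapsto b_+$. It contains $e=(1,\ldots,1)$ and the vectors $b^i=\ell(u_i)-\ell(v_i)$. By \eqref{eq:peak}, for small $\epsilon>0$ the vector $(\epsilon e-b^i)_+$ is $\epsilon$ times the $i$th coordinate vector. Hence $E=\mathbb R^N$, and $\cC$ has nonempty interior.

Finally, the solutions with $\sup_Xu=0$ are bounded in $L^1(dV)$. Their differences are constant $dV$-almost everywhere on the sets $A_i$, which have positive volume. Their images under $\ell$ are therefore bounded. Thus $\cC/\mathbb Re$ is a compact convex set with nonempty interior in $\mathbb R^N/\mathbb Re$. This completes the proof of (ii).
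\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:connected}]
Each $A_i$ agrees up to a null set with a contact set $K(u,v)$. Apply Proposition~\ref{prop:strong} on each component of $G$. Since $X\setminus G$ is null, $A_i$ is a union of components up to a null set. The sets $A_i$ are disjoint and have positive measure, so $N=1$ when $G$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:klt}]
Let $\pi:X\to Y$ be a log resolution, obtained by blowups, which is an isomorphism over $Y_{\mathrm{reg}}$. As in \cite{EGZ09,GL23}, the form $\omega=\pi^*\omega_Y$ is semipositive and big, and $c\mu_Y$ lifts to $f\,dV$ with $f\in L^p$ for some $p>1$. The density is continuous and positive on $G=\pi^{-1}(Y_{\mathrm{reg}})$. This set is connected and has full volume. Solutions on $Y$ pull back to elements of $\cS$, so Theorem~\ref{th:connected} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pinching}]
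If $\omega_u^n=\omega_v^n$ and $u-v$ is not constant, then $K(u,v)$ and $K(v,u)$ are disjoint. Proposition~\ref{prop:mass} gives $\int_X\omega_u^n\ge2v_-(\omega)$, which proves the first assertion.

Suppose that $\omega_0\le\omega\le\Lambda\omega_0$. For $u\in\cP$, put $\phi=P_{\omega_0}(u)$. Then $\phi\in\cP$ and $\phi\le u$. By (b) and (a),
\[
(\omega_0+\ddc\phi)^n\le\ind_{\{\phi=u\}}\omega_\phi^n\le\omega_u^n\le(\Lambda\omega_0+\ddc u)^n .
\]
Since $\omega_0$ is closed, integration gives $\int_X\omega_0^n\le\int_X\omega_u^n\le\Lambda^n\int_X\omega_0^n$. The remaining assertions follow from Theorem~\ref{th:main}(iii) and the first assertion.
\end{proof}

\section{Disjoint pseudoconcave domains}

From now on, $n\ge3$. Let $M=\{t\le0\}$ be a compact domain with nonempty smooth boundary, where $t$ is a defining function. We call $M$ \emph{concave} if at each boundary point the restriction of $\ddc t$ to $\ker\partial t$ has a negative eigenvalue. This condition does not depend on $t$.

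\begin{theorem}\label{th:concave}
For every $N$, the manifold $X$ contains $N$ pairwise disjoint connected concave domains.
\end{theorem}

Since $X$ may contain no compact curve, we work with local curves whose boundaries are covered by other local curves.

\begin{definition}
A \emph{curve} is a set $C=\overline V\cap\{g=0\}$, where $V$ is a relatively compact open subset of a chart and $g$ is a holomorphic map from a neighborhood of $\overline V$ to $\mathbb C^{n-1}$. We put $bC=C\cap\partial V$.

A \emph{trap} in an open set $W\subset X$ is a nonempty compact set $L\subset W$ such that every $x\in L$ belongs to $C\setminus bC$ for some curve $C\subset W$ with $bC\subset\Int L$. The trap is \emph{linear} if each $C$ can be chosen as an affine disc $\{x+\zeta a:|\zeta|\le1\}$ in a chart.
\end{definition}

For example, $X$ is a linear trap in itself. We write $\cH^s$ for Hausdorff measure and $\mathbb D_R$ for the open disc of radius $R$. Recall that $\cH^s(E)=0$ implies $\cH^{s+2}(E\times\overline{\mathbb D}_1)=0$.

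\begin{lemma}\label{lem:avoid}
Suppose that $W$ contains a linear trap. If $E\subset X$ is compact and $\cH^{2n-2}(E)=0$, then some open set $W'\cc W\setminus E$ contains a linear trap.
\end{lemma}
\begin{proof}
In a chart, call $a$ good for $x$ if $x+\zeta a\notin E$ for $0<|\zeta|\le1$. The other vectors lie in the image of a set of zero $\cH^{2n}$-measure under the locally Lipschitz map $(y,\zeta)\mapsto(y-x)/\zeta$, $y\in E$. Hence, for each $x$, almost every $a$ is good.

Let $L$ be a linear trap in $W$ and let $x_0\in L$. After a small perturbation, the vector $a_0$ of its disc is good for $x_0$. There are then compact neighborhoods $U$ of $x_0$ and $A$ of $a_0$ such that the discs with $(x,a)\in U\times A$ lie in $W$ and have boundary in $\Int L\setminus E$. Cover $L$ by finitely many such sets $U$. Let $L'\subset\Int L\setminus E$ be a compact neighborhood of the union of all the corresponding boundary circles.

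Each $x\in L'$ lies in one of the sets $U$. Choosing $a\in A$ good for $x$, we obtain a disc centered at $x$, contained in $W\setminus E$, with boundary in $\Int L'$. Its small translates have the same properties. By compactness of $L'$, all these discs can be chosen in a fixed open set $W'\cc W\setminus E$.
\end{proof}

The next lemma allows a thin set to stand in for an open one. J\"oricke \cite{Joricke06} constructed sets of Hausdorff dimension one whose polynomial hulls have interior. We need actual curves, and use a cross as in Siciak's theorem \cite{Siciak69}.

\begin{lemma}\label{lem:cross}
There are $R>1$ and a compact set $E_0\subset\overline{\mathbb D}_R^n$ with $\cH^2(E_0)=0$ and the following property. For every neighborhood $U$ of $E_0$ and every $x\in\overline{\mathbb D}_1^n$, there is a curve $C\subset\overline{\mathbb D}_R^n$ with $x\in C\setminus bC$ and $bC\subset U$.
\end{lemma}
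\begin{proof}
Put $b=2^n$, $R=4(4b)^n$ and $q(\zeta)=\zeta^2-b^2$. Let $q_k$ be the $k$th iterate of $q$. The two inverse branches $\pm\sqrt{b^2+\zeta}$ map $\overline{\mathbb D}_{2b}$ into itself, with Lipschitz constant at most $1/b$. Hence the compact sets $J_k=q_k^{-1}(\overline{\mathbb D}_{2b})$ decrease, and $J_k$ is a union of $2^k$ sets of diameter at most $4b^{1-k}$. Put $J=\bigcap_kJ_k$ and
\[
E_0=\bigcup_{j=1}^n\{z:|z_j|=R,\ z_l\in J\text{ for all }l\ne j\}.
\]
This set is covered by $O(2^{k(n-1)}b^k)$ sets of diameter $O(b^{-k})$. Thus $\cH^2(E_0)=0$.

For $r\ge2b$ and $|\zeta|=r$, we have $r^2/2\le|q(\zeta)|\le2r^2$. By induction,
\[
|q_k|\le(4b)^{2^k}\ \text{ on }\overline{\mathbb D}_1,\qquad
|q_k|\ge2^{2^k}(4b)^{n2^k}\ \text{ on }\partial\mathbb D_R .
\]
Let $\sigma_l$ be the $l$th elementary symmetric polynomial. Define $C\subset\overline{\mathbb D}_R^n$ by the $n-1$ equations
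\[
\sigma_l\bigl(q_k(z_1),\ldots,q_k(z_n)\bigr)=c_l\qquad(2\le l\le n),
\]
where the constants are chosen so that $x\in C$. Then $|c_l|\le2^n(4b)^{n2^k}$.

Let $z\in bC$, say with $|z_1|=R$. Put $y_j=q_k(z_j)$ and $y'=(y_2,\ldots,y_n)$. The equations read
\[
y_1\sigma_{l-1}(y')+\sigma_l(y')=c_l,\qquad\text{where }\sigma_n(y')=0 .
\]
Descending induction gives $|\sigma_l(y')|\le n2^n2^{-2^k}$ for $1\le l\le n-1$. For large $k$, the numbers $y_2,\ldots,y_n$ are therefore the roots of a monic polynomial with small lower coefficients, and they lie in $\overline{\mathbb D}_{2b}$. Thus $z_2,\ldots,z_n\in J_k$. Since $J_k\downarrow J$, we have $bC\subset U$ for large $k$.
\end{proof}

\begin{proposition}\label{prop:split}
If $W$ contains a linear trap, there are disjoint open sets $W_1,W_2\subset W$ such that $W_1$ contains a linear trap and $W_2$ contains a trap.
\end{proposition}
\begin{proof}
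Thicken each disc of a linear trap $L$ to a thin coordinate polydisc, relatively compact in $W$ and in its chart, whose distinguished boundary lies in $L$. Finitely many of these open polydiscs $P_i$ cover $L$. Let $P$ be their union and let $T$ be the union of their distinguished boundaries. Then $T\subset P$.

Identify $P_i$ with $\mathbb D_1^n$. For $x\in P_i$, define a curve $D_{i,x}\subset\overline P_i$ by
\[
\frac{z_1-x_1}{1-\bar x_1z_1}=\cdots=\frac{z_n-x_n}{1-\bar x_nz_n}.
\]
It is a disc through $x$ with boundary in $T$. It is parametrized by the common value $\zeta\in\overline{\mathbb D}_1$ of these quotients, smoothly in $(x,\zeta)$.

The set $T$ has real dimension $n<2n-2$. By Lemma~\ref{lem:avoid}, some $W'\cc W\setminus T$ contains a linear trap. Center at each point of $T$ a small rescaled copy of $\overline{\mathbb D}_R^n$ contained in $P\setminus\overline{W'}$. Keep finitely many of them, so that the corresponding copies of $\mathbb D_1^n$ cover $T$. Let $Q$ and $E_1$ be the unions of the corresponding copies of $\overline{\mathbb D}_1^n$ and $E_0$. Write $E_1$ as a union of compact sets $E^i\subset P_i$, and put
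\[
E_2=\bigcup_i\bigcup_{x\in E^i}D_{i,x}.
\]
This set is compact and $\cH^4(E_2)=0$. Since $2n-2\ge4$, Lemma~\ref{lem:avoid} gives an open set $W_1\cc W'\setminus E_2$ containing a linear trap.

The set $W_2=W\setminus\overline{W_1}$ contains $E_2$ and the chosen copies of $\overline{\mathbb D}_R^n$. Choose compact neighborhoods $U_i\subset P_i$ of $E^i$ such that $D_{i,x}\subset W_2$ for all $x\in U_i$. By Lemma~\ref{lem:cross}, each point of $Q$ lies on a curve in $W_2$ with boundary in $\bigcup_i\Int U_i$. Each $x\in U_i$ lies on $D_{i,x}$, whose boundary is in $T\subset\Int Q$. Hence $Q\cup\bigcup_iU_i$ is a trap in $W_2$.
\end{proof}

It remains to pass from a trap to a domain with smooth boundary. Functions that are $q$-convex with corners cannot in general be smoothed without loss \cite{DF85}. Here the obstruction is reduced to finitely many points, which we cover by additional tubes.

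\begin{proposition}\label{prop:smooth}
If an open set $W\ne X$ contains a trap, it contains a connected concave domain.
\end{proposition}
\begin{proof}
Call a function \emph{$2$-positive} at a point if its complex Hessian there has at least two positive eigenvalues. Equivalently, every complex hyperplane contains a vector on which the Hessian is positive. For a finite family $(F_j)$ in $C^\infty(X)$, put $F_*=\max_jF_j$ and $Z_j=\{F_j=F_*=0\}$. Call the family \emph{good} if
\[
\{F_*\ge0\}\subset W,\qquad\{F_*>0\}\ne\varnothing,\qquad\text{each }F_j\text{ is $2$-positive on }Z_j .
\]
By compactness, these conditions survive $C^2$-small perturbations.

\emph{Step 1: tubes.} Let $C=\overline V\cap\{g=0\}\subset W$ be a curve, let $x\in C\setminus bC$, and let $O$ be an open set containing $bC$. In the coordinates of the chart, put
\[
\rho_\lambda=|z|^2-\log|g|^2-\lambda,\qquad S_\lambda=\overline V\cap\{\rho_\lambda\ge0\}.
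\]
Where $g\ne0$, the form $\ddc\log|g|^2$ vanishes on $\{\xi:dg(\xi)\in\mathbb Cg\}$. This space has dimension at least two, so $\rho_\lambda$ is $2$-positive there. The compact sets $S_\lambda$ decrease to $C$. For large $\lambda$, we thus have $S_\lambda\subset W$ and $S_\lambda\cap\partial V\subset O$.

Choose $\chi\in C_c^\infty(V)$, with $0\le\chi\le1$, equal to one near $(S_\lambda\setminus O)\cup\{x\}$. Choose a smooth nondecreasing function $\tau$, constant near $+\infty$, with $\tau(s)=s$ for $|s|\le1$. Then $F=\chi\,\tau(\rho_\lambda)-(1-\chi)$ is smooth on $X$, and
\begin{equation}
F(x)>0,\qquad\{F\ge0\}\subset S_\lambda,\qquad F=\rho_\lambda\ \text{ near }\{F=0\}\setminus O.\label{eq:tube}
\end{equation}
Apply this at each point of a trap $L$, with $O=\Int L$. Finitely many of the sets $\{F>0\}$ cover $L$, and the corresponding functions form a good family.

\emph{Step 2: general position.} In the space of $1$-jets, the conditions $F_j=0$, $dF_j=0$ have codimension $2n+1$. For $i\ne j$, the conditions
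\[
F_i=F_j=0,\qquad\partial F_i\ne0,\qquad\partial F_j\in\mathbb C\,\partial F_i
\]
define a submanifold of codimension $2n$. By Thom's transversality theorem, we may perturb the good family so that zero is a regular value of each $F_j$, and so that each compact set $\{F_i=F_j=0,\ \partial F_i\wedge\partial F_j=0\}$ is finite. Call a point of such a set \emph{exceptional} if $F_*$ vanishes there.

\emph{Step 3: removal of exceptional points.} Let $y\in Z_j$ be exceptional. Choose $\xi\in\ker\partial F_j(y)$ on which $\ddc F_j(y)$ is positive. In a chart, choose a vector $\xi'$ cancelling the harmonic quadratic term, so that
\[
F_j(y+\zeta\xi+\zeta^2\xi')=c|\zeta|^2+O(|\zeta|^3),\qquad c>0 .
\]
For small $r$, this parametrizes an embedded disc $\{|\zeta|\le r\}$ through $y$, contained in $W$, with boundary in $O=\{F_*>0\}$. We may take the discs for different exceptional points disjoint. These properties survive a small change of $\xi$. For almost every $\xi$, the closed disc is transverse to all the hypersurfaces $\{F_i=0\}$. For $\zeta\ne0$ this follows from parametric transversality, and at $\zeta=0$ it means that $\partial F_i(\xi)\ne0$ whenever $F_i(y)=0$.

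Choose coordinates $(\zeta,w)$ in which the disc is $\{|\zeta|\le r,\ w=0\}$. Transversality says that $\partial F_i/\partial\zeta\ne0$ at its points where $F_i=0$. Apply Step 1 to this disc, with $g=w$, $x=y$ and the above set $O$. On $\{\rho_\lambda=0\}$, as $\lambda\to\infty$, we have uniformly
\[
w\to0,\qquad\partial\rho_\lambda/\partial\zeta=O(1),\qquad|\partial\rho_\lambda/\partial w|\to\infty .
\]
Hence, for large $\lambda$, the covectors $\partial\rho_\lambda$ and $\partial F_i$ are linearly independent on $\{\rho_\lambda=F_i=0\}$. The new sets $S_\lambda$ are also pairwise disjoint for large $\lambda$.

Adjoin the new functions to the family. By \eqref{eq:tube}, the enlarged family is good and its maximum is positive at all the former exceptional points. It therefore satisfies
\begin{equation}
\partial F_i\wedge\partial F_j\ne0\quad\text{on }Z_i\cap Z_j\qquad(i\ne j).\label{eq:indep}
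\end{equation}

\emph{Step 4: smoothing.} Put $\Phi_k=\sum_je^{kF_j}$. Then
\begin{equation}
\frac1k\ddc\Phi_k=\sum_je^{kF_j}\bigl(\ddc F_j+k\,dF_j\wedge d^cF_j\bigr).\label{eq:Phi}
\end{equation}
We claim that $\Phi_k$ is $2$-positive on $\{1\le\Phi_k\le2\}$ for large $k$. Otherwise, along a sequence $k\to\infty$, there are points $y_k$ of this set and complex hyperplanes $H_k$ at $y_k$ on which $\ddc\Phi_k\le0$. We may assume that $y_k\to y$, $H_k\to H$ and $e^{kF_j(y_k)}\to s_j$. Then $\sum s_j\ge1$, and $y\in Z_j$ whenever $s_j>0$. Passing to the limit in \eqref{eq:Phi} gives
\[
\partial F_j(y)|_H=0\ \text{ if }s_j>0,\qquad\sum_js_j\,\ddc F_j(y)|_H\le0 .
\]
By \eqref{eq:indep}, exactly one $s_j$ is positive. The second relation then contradicts the $2$-positivity of $F_j$. This proves the claim.

For large $k$ we also have $\{\Phi_k\ge1\}\subset W$ and $\max_X\Phi_k>2$. Let $c\in(1,2)$ be a regular value of $\Phi_k$. Any connected component of $\{\Phi_k\ge c\}$ is concave; its boundary is nonempty because $W\ne X$.
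\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:concave}]
Start with $W=X$ and apply Proposition~\ref{prop:split} $N$ times, each time inside the set $W_1$ just obtained. This gives $N$ disjoint proper open subsets of $X$, each containing a trap. Apply Proposition~\ref{prop:smooth} to each of them.
\end{proof}

\section{An application: solution sets of every dimension}

We construct a form $\theta$ that degenerates along the concave directions of the boundaries. In Fichera's theory of degenerate elliptic operators \cite{OR73}, such a boundary transmits information in one direction only. Explicit barriers will be enough here.

\begin{proof}[Proof of Theorem~\ref{th:realization}]
Let $M_1,\ldots,M_N$ be given by Theorem~\ref{th:concave}. Choose $t\in C^\infty(X)$ with $\bigcup_iM_i=\{t\le0\}$ and $dt\ne0$ on $\Sigma=\{t=0\}$.

\emph{The metric and the density.} Near $\Sigma$, put $H=\ker\partial t$. Let $\mathcal L$ be the $\gamma$-selfadjoint endomorphism of $H$ defined by $\ddc t$. There is $\eta>0$ such that its smallest eigenvalue is at most $-2\eta$ near $\Sigma$. Choose $\vartheta\in C^\infty(\mathbb R)$, zero on $(-\infty,-2\eta]$ and positive elsewhere. Define a smooth form $\theta$ near $\Sigma$ by keeping the $\gamma$-orthogonal splitting $H\oplus H^\perp$ orthogonal and setting
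\[
\theta=\gamma\bigl((\vartheta(\mathcal L)+t^2)\,\cdot\,,\cdot\bigr)\ \text{ on }H,\qquad\theta=\gamma\ \text{ on }H^\perp .
\]
Using a partition of unity, extend $\theta$ from a smaller neighborhood of $\Sigma$ to a smooth form on $X$ which is positive off $\Sigma$.

On $\Sigma$, the kernel of $\theta$ is the sum of the eigenspaces of $\mathcal L$ with eigenvalue at most $-2\eta$. Thus $\theta$ has a positive lower bound on the compact set of unit vectors on which $\ddc t\ge0$. Consequently
\[
\omega=\theta-\epsilon\,\ddc t
\]
is a Hermitian metric for small $\epsilon>0$. Put $u=\epsilon t$ and $f=\theta^n/dV$. Then $\omega_u=\theta$, so $f$ is admissible and $u\in\cS$. The density $f$ is smooth and vanishes exactly on $\Sigma$.

\emph{Barriers.} Write $\Delta_\theta=\tr_\theta\ddc$. Let $\lambda_k$ be the eigenvalues of $\mathcal L$. Choose $t_0>0$ so small that $t$ has no critical value in $[0,t_0]$ and, on $\{0<t\le t_0\}$,
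\[
\Delta_\theta t=\sum_k\frac{\lambda_k}{\vartheta(\lambda_k)+t^2}+O(1)\le-\frac\eta{t^2},\qquad
\tr_\theta(dt\wedge d^ct)\le C_0,\qquad\theta\ge t^2\gamma .
\]
For the first inequality, note that the smallest eigenvalue contributes at most $-2\eta/t^2$, while the terms with $\lambda_k\ge0$ are bounded. Put $\delta=\eta/(2C_0)$ and $\psi(t)=e^{-\delta/t}$. Since $\psi'=\delta t^{-2}\psi$ and $\psi''\le\delta^2t^{-4}\psi$, we obtain
\[
\Delta_\theta\psi(t)\le-\tfrac12\eta\delta\,t^{-4}\psi(t),\qquad|\ddc\psi(t)|_\theta\le Ct^{-6}\psi(t),
\]
where $|\cdot|_\theta$ is the Hilbert--Schmidt norm. Hence, on $\{0<t\le t_0\}$, the function $g=\psi(t)$ satisfies
\begin{equation}
|\ddc g|_\theta\le C,\qquad|\ddc g|_\theta^2\le-C\Delta_\theta g.\label{eq:barrier}
\end{equation}
Let $g$ be any smooth function satisfying \eqref{eq:barrier}. Since $\log(1+x)\ge x-x^2$ for $|x|\le\frac12$, for all small $s>0$ we have
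\begin{equation}
\theta-s\,\ddc g>0,\qquad
\log\frac{(\theta-s\,\ddc g)^n}{\theta^n}\ge-s\Delta_\theta g-s^2|\ddc g|_\theta^2\ge0.\label{eq:sub}
\end{equation}

Put $B=4/\psi(t_0)$ and choose $t_1\in(0,t_0)$ with $B\psi(t_1)<1$. The operator $\Delta_\theta$ is elliptic on the compact manifold $\{t\ge t_1\}$, each component of which has nonempty boundary. Solve $\Delta_\theta g_0=-1$ there with zero boundary values. After rescaling and adding a constant, we have $2\le g_0\le3$, and $g_0$ satisfies \eqref{eq:barrier}.

\emph{The critical sets.} Fix $i$. Let $a$ be the locally constant function on $\{t\le t_0\}$ equal to zero on $M_i$ and its collar, and to one elsewhere. Define
\[
h=\begin{cases}
a,&t\le0,\\
a+B\psi(t),&0<t\le t_1,\\
\min\{a+B\psi(t),g_0\},&t_1\le t\le t_0,\\
g_0,&t\ge t_0.
\end{cases}
\]
The minimum equals its first entry near $\{t=t_1\}$ and its second entry near $\{t=t_0\}$. The function $h$ is smooth across $\Sigma$. By \eqref{eq:sub} and (a), $v=u-sh$ is a subsolution for small $s>0$. Moreover, $h\ge0$ vanishes exactly on $M_i$, so $K(u,v)=M_i$.

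By Lemma~\ref{lem:minimal}, each $M_i$ contains a critical set. By Theorem~\ref{th:connected}, every critical set is, up to a null set, a union of components of $X\setminus\Sigma$. These components are the sets $\Int M_i$ and the components of $\{t>0\}$. The continuous function $h$ is nonconstant on each component of $\{t>0\}$, so by Lemma~\ref{lem:rigid} none of the latter occurs in a critical set. Up to null sets, the critical sets are therefore exactly $M_1,\ldots,M_N$. Hence $N(\omega,f)=N$.
\end{proof}

The hypothesis $n\ge3$ enters in Proposition~\ref{prop:split}, through the inequalities $n<2n-2$ and $4\le2n-2$. Theorems~\ref{th:main}, \ref{th:connected} and~\ref{th:pinching} need no restriction on $n$.

\end{document}
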